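\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Sch}{\mathscr S}
\newcommand{\Du}{\mathscr A}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\mathbf c}

\begin{document}

\title{\bf\Large Almost sure well-posedness and inviscid limit for the Landau--Lifshitz equation with infinite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\noindent{\bf Abstract.} We consider the Landau--Lifshitz equation $\phi_t=\phi\times\Delta\phi+\nu(\Delta\phi+|\nabla\phi|^2\phi)$ on $\R^n$, $n\ge2$, with damping $\nu\in[0,1]$ and spatially localized Gaussian data of regularity $s>1/2$. This threshold does not depend on $n$, and the data may have infinite energy in every ball. Almost surely there is a unique solution on a time interval independent of $\nu$, and it converges at an algebraic rate to a Schr\"odinger map as $\nu\to0$. For small amplitude, with high probability, this Schr\"odinger map is global and scatters. In the energy critical dimension $n=2$ the results reach almost half a derivative below the energy space.

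\medskip
\noindent{\bf Mathematics Subject Classification.} 35Q55, 35Q60, 35R60.

\noindent{\bf Key words and phrases.} Landau--Lifshitz equation; Schr\"odinger maps; Random data; Inviscid limit.\par}

\section{Introduction}

This paper concerns the initial value problem for the Landau--Lifshitz equation
\begin{equation}\label{LL}
\phi_t=\phi\times\Delta\phi+\nu(\Delta\phi+|\nabla\phi|^2\phi),\qquad \phi(0,x)=\phi_0(x),
\end{equation}
where $\phi(t,x)\in\mathbb S^2$, $x\in\R^n$, $n\ge 2$ and $\nu\in[0,1]$. It describes the magnetization of an isotropic ferromagnet, and $\nu$ is the Gilbert damping. For $\nu=0$ it is the Schr\"odinger map equation. The energy is $\frac12\int|\nabla\phi|^2$, and the scale invariant Sobolev space is $\dot H^{n/2}$. In the stereographic coordinate
$\phi=\Pi(u)=(2\,{\rm Re}\,u,\,2\,{\rm Im}\,u,\,1-|u|^2)/(1+|u|^2)$, Eq. \eqref{LL} becomes
\begin{equation}\label{GL}
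u_t=(\nu+i)\big(\Delta u-\Gamma(u)\nabla u\cdot\nabla u\big),\qquad \Gamma(u)=\frac{2\bar u}{1+|u|^2},\qquad u(0)=f.
\end{equation}

Smooth local Schr\"odinger maps were constructed in \cite{SSB,DW,McG}. For small data, Ionescu and Kenig \cite{IK} proved local well-posedness in $H^s$ for $s>(n+1)/2$, and Bejenaru \cite{Be} reached $s>n/2$. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} obtained global solutions for small data in $\dot H^{n/2}$, $n\ge2$. Li, Sun and Zhao \cite{LSZ} recently proved sharp decay for small localized data in $H^{1+}(\R^2)$. Their introduction also surveys the extensions of \cite{BIKT} to K\"ahler targets and to $\dot B^1_{2,\infty}(\R^2)$. Equivariant self-similar solutions of infinite energy were found in \cite{GSZ}. All of these results are at or above the scaling regularity.

For fixed $\nu>0$ the equation is parabolic, and it can be solved for small data in BMO \cite{GdL}. The estimates depend on $\nu$. Guo and Huang \cite{GH} obtained uniform estimates and the inviscid limit for small data in $\dot B^{n/2}_{2,1}$, $n\ge3$.

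Since the work of Bourgain \cite{Bo} and Burq and Tzvetkov \cite{BT}, it is known that random data can lead to well-posedness below scaling. On $\R^n$ one usually randomizes the frequency-uniform decomposition of the data \cite{LM,BOP}. This was combined with anisotropic smoothing estimates in \cite{DLM}. Derivative nonlinearities are harder, because the Duhamel term is no smoother than the data. Methods for such problems were developed in \cite{Br,DNY}. Among geometric equations, Krieger, L\"uhrmann and Staffilani \cite{KLS} treated the energy critical Maxwell--Klein--Gordon system with small random data below the energy space. Bringmann, L\"uhrmann and Staffilani \cite{BLS} treated one-dimensional wave maps with Brownian data.

This raises two questions for \eqref{LL}. Do random data below the energy space determine a Schr\"odinger map? If so, is it the limit of the damped solutions? For $n\ge 2$ we know of no earlier result that gives a unique Schr\"odinger map from data which are nowhere locally in $H^1$. We answer both questions affirmatively for localized Gaussian data of any regularity $s>1/2$.

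\subsection{Main results}

Let $(g_k)_{k\in\mathbb Z^n}$ be independent standard complex Gaussian variables, and let $(\varphi_k)_{k\in\mathbb Z^n}$ be a bounded family in the Schwartz space $\Sch$. We take $\phi_0=\Pi(f)$, where
\begin{equation}\label{data}
f(x)=\eps\sum_{k\in\mathbb Z^n}\frac{g_k}{\jb k^{s+n/2}}\,e^{ik\cdot x}\varphi_k(x),\qquad \eps>0.
\end{equation}
One example is the Wiener randomization of a function $f_0$ with $|\partial^\alpha\hat f_0(\xi)|\le C_\alpha\jb\xi^{-s-n/2}$ for all $\alpha$. Another is $\varphi_k=\varphi$, which gives a localized fractional Gaussian field. In the second example, $\mathbb E\|f\|_{H^s(B)}^2=\infty$ for every ball $B$ on which $\varphi\ne0$. By Fernique's theorem and the zero-one law, $f\notin H^s(B)$ almost surely. If $s>1$, then \eqref{data} is also of this form with $s=1$. We therefore assume throughout that
\[
n\ge2,\qquad 1/2<\sigma<s\le1 .
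\]

Put $\phi_\infty=(0,0,1)$. Weak solutions of \eqref{LL} are defined by writing $\phi\times\Delta\phi={\rm div}(\phi\times\nabla\phi)$. Uniqueness refers to the class
\begin{equation}\label{class}
\phi-\phi_\infty\in C([0,T];L^2),\qquad \nabla\phi\in L^2(0,T;L^\infty),\qquad \jb x^{-1}\nabla\phi\in L^2(0,T;L^2).
\end{equation}
Let $I_\nu=\{t\ge0:\nu t\le1\}$, so that $I_0=[0,\infty)$.

\begin{thm}\label{T1}
For $0<\eps\le1$ there is an event of probability at least $1-Ce^{-1/(C\eps^2)}$ on which the following holds for all $\nu\in[0,1]$. Eq. \eqref{GL} with data \eqref{data} has a solution $u^\nu\in C(I_\nu;H^\sigma)$ such that
\[
\|u^\nu(t)\|_{H^\sigma}\le C,\qquad \|\nabla u^\nu(t)\|_{L^\infty}\le C\min(t^{\sigma-1},t^{-3/4}).
\]
Here $C$ is independent of $\nu$ and $\eps$. For every $T\in I_\nu$, $\Pi(u^\nu)$ is the only weak solution of \eqref{LL} in the class \eqref{class}. The smooth solutions obtained by restricting \eqref{data} to $|k|\le 2^j$ converge to $u^\nu$ in $L^\infty(I_\nu;H^\sigma)$. For $\nu=0$ the solution is global, and $e^{-it\Delta}u^0(t)$ converges in $H^\sigma$ as $t\to\infty$.
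\end{thm}

\begin{thm}\label{T2}
On the same event, for every $T>0$ we have $u^\nu\to u^0$ in $C([0,T];H^\sigma)$ as $\nu\to0$. Moreover,
\[
\|u^\nu-u^0\|_{C([0,T];L^2)}\le C(\nu T)^{\sigma/2},\qquad \nu T\le1 .
\]
\end{thm}

\begin{thm}\label{T3}
Let $\eps>0$ be arbitrary. Almost surely there is $T>0$ such that, for every $\nu\in[0,1]$, Eq. \eqref{GL} with data \eqref{data} has a solution $u^\nu\in C([0,T];H^\sigma)$. On $[0,T]$, the bounds, the uniqueness and the approximation in Theorem \ref{T1} hold, and so do the conclusions of Theorem \ref{T2}. The constant $C$ is now random, but it is independent of $\nu$.
\end{thm}

\begin{rem}
The exponent $1/2$ is the limit of the class \eqref{class} already for free waves. If $\varphi_k=\varphi$ does not vanish on a ball $B$, then a large frequency $k$ contributes at least a constant times $|k|^{1-2s-n}$ to $\mathbb E\int_0^T\!\int_B|\nabla e^{it\Delta}f|^2$. The sum diverges for $s\le1/2$. We do not claim ill-posedness in that range. The localization in \eqref{data} and the size of the individual coefficients are both used, so the theorems do not cover the Wiener randomization of an arbitrary element of $H^s$.
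\end{rem}

We outline the proof. Write
\[
z=\nu+i,\qquad L=\partial_t-z\Delta,\qquad G(t)=e^{zt\Delta},\qquad \Du F(t)=\int_0^tG(t-t')F(t')\,dt'.
\]
The basic linear tool is the anisotropic smoothing estimate
\begin{equation}\label{aniso}
\|\partial_{x_j}\Du F\|_{L^\infty_{x_j}L^2_{t,x'}}\le C\|F\|_{L^1_{x_j}L^2_{t,x'}},
\end{equation}
where $x'$ denotes the remaining space variables. For $\nu=0$ it goes back to \cite{KPV,LP}. Han, Wang and Guo \cite{HWG} proved it uniformly in $\nu$, and paired it with uniform maximal function estimates to obtain inviscid limits. Our data are too rough for deterministic maximal function estimates. We replace them by a pointwise bound on the nonlinear solution, which we prove by a bootstrap argument with two parts.

The first part is deterministic. If a family of solutions satisfies the pointwise bound, and its data depend smoothly on a parameter in $L^2$, then so do the solutions, with no loss of derivatives (Proposition \ref{par}). This uses \eqref{aniso}, the null identity of \cite{Be}, and an interpolation which, like Young's integral, needs H\"older exponent above $1/2$.

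The second part recovers the pointwise bound at frequency $N$. Multiply $g_k$ by $e^{ik\cdot h}$ for $|k|\gtrsim N^{1-\delta}$. This preserves the law of the data, and Gaussian concentration shows that it changes $P_Nu(t,x)$ by at most about $N^{-s}$. On the other hand, translation invariance and the first part show that the average of $P_Nu(t,x)$ over $h$ is negligible. No expansion of the solution in the Gaussian variables is needed. Controlling fluctuations by a Gaussian inequality and treating the mean separately is familiar from singular parabolic equations; see \cite{LOTT,CM}.

Sections 2 and 3 contain the deterministic estimates, and Section 4 contains the pointwise bound. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 5, 6 and 7. The Appendix treats smooth solutions, uniqueness and a Gaussian lemma.

\subsection{Notation}

Set $\jb x=(1+|x|^2)^{1/2}$ and
\[
\kappa=\tfrac15(\sigma-\tfrac12),\qquad \beta=\tfrac12+\kappa,\qquad \sigma_0=\tfrac12+4\kappa,\qquad s_0=\tfrac12(s+\sigma).
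\]
Fix $\delta\in(0,1/8]$ such that
\begin{equation}\label{delta}
(s+\tfrac n2)(1-\delta)^2\ge\sigma+\tfrac n2+2\delta,\qquad s_0(1-\delta)>\sigma,\qquad \sigma(1-\delta)>\tfrac12 .
\end{equation}
Then fix an integer $\ell\ge\max(2(n+4)/\delta,\ell_0)$, with $\ell_0$ as in Lemma \ref{smooth}. Constants may depend on these numbers and on the bounds for $(\varphi_k)$. Any other dependence is indicated. In particular, they do not depend on $\nu$, $\eps$ or $T$.

We work on a finite interval $[0,T]$ and write $L^pL^q=L^p(0,T;L^q(\R^n))$. The letters $J,K,M,N,R$ denote numbers in $\{1,2,4,\dots\}$. The operator $P_{\le N}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. We put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. The operator $\tilde P_N$ is a similar projection with $\tilde P_NP_N=P_N$. Its symbol is supported in $|\xi|\le4N$, and also in $|\xi|\ge N/4$ if $N\ge2$.

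Define the weights and norms
\begin{gather*}
W_{N,j}(t,x)=\frac{\jb t^{1/4}}{\jb{Nt}}\Big\langle\frac{x}{\jb{Nt}}\Big\rangle^{-j},\qquad
\|u\|_Y=\sup_NN^\sigma\|W_{N,3}^{-1}P_Nu\|_{L^\infty L^\infty},\\
\|a\|_Z=\sup_NN^{\sigma_0}\|W_{N,2}^{-1}P_Na\|_{L^\infty L^\infty}+\|La\|_{L^1(0,\min(T,1);L^\infty)} .
\end{gather*}
We write $Y_T$ when the interval matters. The weights satisfy
\begin{equation}\label{W}
W_{N,j}\le1,\qquad \|W_{N,j}\|_{L^2L^\infty}\lesssim N^{-1/2},\qquad W_{N,j}(t,x+y)\lesssim\jb{y/\jb{Nt}}^jW_{N,j}(t,x).
\end{equation}
By the last inequality, a derivative of $P_Nu$ costs a factor $N$ in these weighted norms. Summation in $N$ gives
\begin{equation}\label{grad}
\|a\|_{L^\infty L^\infty}+\|a\|_{L^2W^{1,\infty}}\lesssim\min(\|a\|_Z,\|a\|_Y),\qquad
\|u(t)\|_{W^{1,\infty}}\lesssim\min(t^{\sigma-1},t^{-3/4})\|u\|_Y .
\end{equation}
In Sections 2 and 3, unknowns $y$ belong to $W^{1,\infty}(0,T;H^\infty)$, sources $F$ to $L^\infty(0,T;H^\infty)$, and coefficients $a$ to $C^1([0,T];\Sch)$. All norms below are then finite. The symbol $a^*$ stands for either $a$ or $\bar a$.

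\section{Smoothing estimates independent of the damping}

For $N\ge2$ define
\begin{align*}
\|y\|_{X_N}&=\|y\|_{L^\infty L^2}+N^{1/2}\|\jb x^{-\beta}y\|_{L^2L^2},\\
\|F\|_{X_N'}&=\inf_{F=F_1+F_2}\big(\|F_1\|_{L^1L^2}+N^{-1/2}\|\jb x^{\beta}F_2\|_{L^2L^2}\big).
\end{align*}
Let $X_1=L^\infty L^2$ and $X_1'=L^1L^2$, and put
\[
\|y\|_X^2=\sum_N\|P_Ny\|_{X_N}^2,\qquad \|F\|_{X'}^2=\sum_N\|P_NF\|_{X'_N}^2,\qquad \|y\|_D=\|y(0)\|_2+\|Ly\|_{X'} .
\]
Then $\|y\|_{L^\infty L^2}\lesssim\|y\|_X$ and $\|F\|_{X'}\lesssim\|F\|_{L^1L^2}$.

\begin{lem}\label{lin}
We have $\|y\|_X\lesssim\|y\|_D$ and $\nu\|\nabla y\|_{L^2L^2}^2\lesssim\|y\|_X\|y\|_D$.
\end{lem}

\begin{proof}
We include a short proof of \eqref{aniso}. Take the Fourier transform in $x'$ and the Laplace transform in $t$, with dual variables $\xi'$ and $p$, ${\rm Re}\,p>0$. Then $\Du$ becomes convolution in $x_j$ with $e^{-\lambda|x_j|}/(2z\lambda)$, where $\lambda^2=|\xi'|^2+p/z$ and ${\rm Re}\,\lambda>0$. The derivative of this kernel is bounded by $1/2$. Apply Minkowski's inequality and Plancherel's theorem, and let ${\rm Re}\,p\to0$. This gives \eqref{aniso}.

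Let $N\ge2$. Since $\beta>1/2$, \eqref{aniso} implies
\[
N\|\jb x^{-\beta}\tilde P_N\Du F\|_{L^2L^2}\lesssim\|\jb x^{-\beta}\nabla\Du F\|_{L^2L^2}\lesssim\|\jb x^\beta F\|_{L^2L^2}.
\]
The $L^2$ identity then gives
\[
\|\tilde P_N\Du F\|_{L^\infty L^2}^2\le2\int_0^T|(\tilde P_NF,\tilde P_N\Du F)|\,dt\lesssim N^{-1}\|\jb x^\beta F\|^2_{L^2L^2}.
\]
Since $G(t)^*f=\overline{G(t)\bar f}$, the dual of this estimate at time $T$ yields $\|\tilde P_NG(t)f\|_{X_N}\lesssim\|f\|_2$. Sources in $L^1L^2$ follow by Minkowski's inequality, and the case $N=1$ is immediate. This proves the first claim. For the second, sum the inequalities
$\nu\|\nabla P_Ny\|^2_{L^2L^2}\le\|P_Ny(0)\|_2^2+\|P_NLy\|_{X_N'}\|P_Ny\|_{X_N}$.
\end{proof}

\begin{lem}\label{mult}
Let $b(t,x)$ have spatial Fourier support in $|\xi|\le4M$. Multiplication by $b$ is bounded on $X$ and on $X'$, with norm $\lesssim M^\kappa(\|b\|_{L^\infty L^\infty}+M^{1/2}\|b\|_{L^2L^\infty})$. Moreover,
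\begin{align}
\|b\nabla y\|_{X'}&\lesssim\big(\|\jb x^{2\beta}b\|_{L^\infty L^\infty}+M\|b\|_{L^1L^\infty}\big)\|y\|_X,\label{b1}\\
\|b\nabla y\|_{X'}&\lesssim\big(\|\jb x^{2\beta}b\|_{L^\infty L^\infty}+\|b\|_{L^1L^\infty}+M^{1/2}\|\jb x^\beta b\|_{L^2L^\infty}\big)\|y\|_X.\label{b2}
\end{align}
\end{lem}

\begin{proof}
If the input has frequency $N\ge32M$, then the product has frequency comparable to $N$. Such inputs contribute $\|b\|_{L^\infty L^\infty}$ to the multiplier norms, and the first terms to \eqref{b1} and \eqref{b2}.

For $N\le16M$ the product has frequency $\lesssim M$, so there are $O(\log2M)$ input and output frequencies. The multiplier bounds follow from
\[
\|bP_Ny\|_{L^2L^2}\le\|b\|_{L^2L^\infty}\|P_Ny\|_{X_N},\qquad
\|bP_NF\|_{L^1L^2}\le(\|b\|_{L^\infty L^\infty}+N^{1/2}\|b\|_{L^2L^\infty})\|P_NF\|_{X_N'}.
\]
Finally, $\|b\nabla P_Ny\|_{L^1L^2}\lesssim N\|b\|_{L^1L^\infty}\|y\|_X$. For $N\ge2$ the same quantity is also $\lesssim N^{1/2}\|\jb x^\beta b\|_{L^2L^\infty}\|y\|_X$. Summing over $N\le16M$ gives \eqref{b1} and \eqref{b2}.
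\end{proof}

Taking $b=P_Ma^*$ and using \eqref{W}, we obtain
\begin{equation}\label{Zmult}
\|a^*y\|_X\lesssim\|a\|_Z\|y\|_X,\qquad \|a^*F\|_{X'}\lesssim\|a\|_Z\|F\|_{X'} .
\end{equation}

The rest of this section is needed only for large data. We call $v\in\Sch$ an \emph{$(A,K)$-background} if $\hat v$ is supported in $|\xi|\le2K$ and $|P_Nv|\le AN^{-\sigma}\jb x^{-2}$ for all $N$. Put
\[
\rho=(1+|v|^2)^{-1},\qquad L_v=L+2z\Gamma(v)\nabla v\cdot\nabla .
\]
For $T\le1$ we have $W_{N,2}^{-1}\le(1+NT)\jb x^2$. Hence a time independent function satisfies
$\|a\|_Z\lesssim\|\jb x^2a\|_{C^{\sigma_0}}+T\|\jb x^2a\|_{C^2}$. It follows that, for $T$ small in terms of $A$ and $K$,
\begin{equation}\label{back}
\|v\|_Z+\||v|^2\|_Z+\|\rho-1\|_Z+\|\Gamma(v)\|_Z+\sup_JJ^\kappa\|P_{>J}v\|_Z\le C_A .
\end{equation}
The constants $C_A$ in \eqref{back} and in the next lemma do not depend on $K$.

\begin{lem}\label{drift}
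There is $T(A,K)\in(0,1]$ such that, for every $(A,K)$-background $v$ and every $T\le T(A,K)$, we have \eqref{back} and
$\|y\|_X\le C_A(\|y(0)\|_2+\|L_vy\|_{X'})$.
\end{lem}

\begin{proof}
We have $\Gamma(v)\nabla v=-\nabla\log\rho+i\alpha$ with $\alpha$ real. Therefore $\psi=\rho y$ satisfies
\[
\psi_t-z\Delta\psi-2\alpha\cdot\nabla\psi+2i\nu\alpha\cdot\nabla\psi=\rho L_vy+V\psi,\qquad \|\alpha\|_{C^2}+\|V\|_\infty\le C_{A,K}.
\]
We use the standard commutator bound $\sum_N\|[P_N,\alpha\cdot\nabla]\psi\|_2^2\lesssim\|\alpha\|_{C^2}^2\|\psi\|_2^2$. It shows that $\psi_N=P_N\psi$ satisfies the same equation with a right side $F_N$ such that
\[
\sum_N\|F_N\|^2_{X_N'}\lesssim\|\rho L_vy\|_{X'}^2+C_{A,K}T^2\|\psi\|_X^2 .
\]
Let $\mathcal E_N=\|\psi_N(0)\|_2^2+\|F_N\|_{X_N'}\|\psi_N\|_{X_N}+C_{A,K}T\|\psi_N\|_{X_N}^2$. In the $L^2$ identity, integrate the real drift by parts and absorb the term $2i\nu\alpha\cdot\nabla\psi_N$ by Young's inequality. This gives
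\[
\|\psi_N\|_{L^\infty L^2}^2+\nu\|\nabla\psi_N\|_{L^2L^2}^2\lesssim\mathcal E_N .
\]

For $N\ge2$ we use the usual positive commutator. Let $\chi(x_j)$ be bounded with $\chi'=\jb{x_j}^{-2\beta}$, and set $B=(iN)^{-1}(\chi\partial_j+\chi'/2)$. Then $B$ is symmetric, $\|B\psi_N\|_{X_N}\lesssim\|\psi_N\|_{X_N}$, and
\begin{align*}
\frac d{dt}(B\psi_N,\psi_N)={}&\frac1N\int\Big(2\chi'|\partial_j\psi_N|^2-\frac{\chi'''}2|\psi_N|^2\Big)dx\\
&+2\,{\rm Re}\big(\nu\Delta\psi_N+2(1-i\nu)\alpha\cdot\nabla\psi_N+F_N,\,B\psi_N\big).
\end{align*}
The operator $\alpha\cdot\nabla+\frac12{\rm div}\,\alpha$ is skew-symmetric, and its commutator with $B$ is $N^{-1}$ times a first order operator. So the real drift contributes at most $C_{A,K}\|\psi_N\|_2^2$. The terms with $\nu$ contribute at most $C\nu\|\nabla\psi_N\|_2^2+C_{A,K}\|\psi_N\|_2^2$. Integrating in $t$ and summing in $j$, we get $N^{-1}\|\jb x^{-\beta}\nabla\psi_N\|^2_{L^2L^2}\lesssim\mathcal E_N$.

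Thus $\|\psi_N\|^2_{X_N}\lesssim\mathcal E_N$ for all $N$. Sum in $N$ and take $T$ small. The factors $\rho^{\pm1}$ are then removed by \eqref{Zmult} and \eqref{back}.
\end{proof}

\section{Nonlinear estimates}

The gradients of our coefficients are unbounded at $t=0$, so we cannot estimate the nonlinearity in $X'$. We use instead the norms
\[
\|y\|_S=\inf\Big\{\sum_j\|y_j\|_X^{1/2}\|y_j\|_D^{1/2}:\ y=\sum_jy_j\ \text{(finite sum)}\Big\},\qquad \|F\|_{S'}=\|\Du F\|_S .
\]
This is the $J$-method of real interpolation \cite{BL}. By Lemma \ref{lin},
\begin{equation}\label{S}
\|y\|_X+\nu^{1/2}\|\nabla y\|_{L^2L^2}\lesssim\|y\|_S\lesssim\|y(0)\|_2+\|Ly\|_{S'},\qquad \|F\|_{S'}\lesssim\|F\|_{X'} .
\end{equation}
If a linear map $\mathcal T$ satisfies $\|\mathcal Ty\|_X\|\mathcal Ty\|_D\le C^2\|y\|_X\|y\|_D$, then its norm on $S$ is at most $C$.

\begin{prop}\label{multi}
For every $k\ge1$,
\[
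\|a_1^*\cdots a_k^*\,\nabla a\cdot\nabla y\|_{S'}+\|a_1^*\cdots a_k^*\,a\nabla y\|_{S'}\le C^k\|a_1\|_Z\cdots\|a_k\|_Z\|a\|_Z\|y\|_S .
\]
\end{prop}

\begin{proof}
Normalize all the $Z$ norms to be $1$. Suppose first that $T\le1$. Then
\[
\|W_{M,2}\|_{L^1L^\infty}\lesssim M^{\kappa-1},\qquad \jb x^{2\beta}W_{M,2}\lesssim M^{2\kappa}.
\]
Let $b=P_Ma^*$ and $\mu=M^{2\kappa-\sigma_0}$. Since $L\bar b=\overline{Lb}+(\bar z-z)\Delta\bar b$, we have $\|Lb\|_{L^1L^\infty}\lesssim1+M^2\|b\|_{L^1L^\infty}\lesssim M\mu$ for both choices of $a^*$. By Lemma \ref{mult}, multiplication by $b$ has norm $\lesssim\mu$ on $X$ and on $X'$, and $\|b\nabla y\|_{X'}\lesssim\mu\|y\|_X$. By the same lemma, the commutator
\begin{equation}\label{null}
[L,b]y=(Lb)y-2z\nabla b\cdot\nabla y
\end{equation}
satisfies $\|[L,b]y\|_{X'}\lesssim M\mu\|y\|_X$.

Put $\mathcal Uy=\Du(bLy)$ and $\mathcal Vy=\Du([L,b]y)$. We have just shown that
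\[
\|\mathcal Uy\|_D\lesssim\mu\|y\|_D,\qquad \|\mathcal Vy\|_D\lesssim M\mu\|y\|_X .
\]
Their sum $\mathcal Uy+\mathcal Vy=by-G(t)(by)(0)$ has $X$ norm $\lesssim\mu\|y\|_X$. Hence, by Lemma \ref{lin},
\[
\|\mathcal Uy\|_X\lesssim M\mu\|y\|_X,\qquad \|\mathcal Vy\|_X\lesssim\mu\|y\|_D .
\]
So both maps have norm $\lesssim M^{1/2}\mu=M^{-2\kappa}$ on $S$, and we can sum in $M$. The bound for $\mathcal U$, applied to $y=\Du F$, gives
\[
\|a^*F\|_{S'}\lesssim\|F\|_{S'}.
\]
The bound for $\mathcal V$ gives $\|[L,a]y\|_{S'}\lesssim\|y\|_S$. Also $\|(La)y\|_{L^1L^2}\lesssim\|y\|_S$, by the definition of $Z$. Thus \eqref{null} gives $\|\nabla a\cdot\nabla y\|_{S'}\lesssim\|y\|_S$. Since $\|a\nabla y\|_{X'}\lesssim\|y\|_X$, the proposition follows for $T\le1$.

Now let $T>1$, and split the source at $t=1$. The Duhamel integral of the first part is obtained from its restriction to $[0,1]$ by continuing with $G(t-1)$. This extension is bounded for the norms $X$ and $D$, and hence for $S$. So the first part is covered by the case $T\le1$.

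On $t\ge1$ we have $\jb x^\beta W_{M,2}\lesssim M^{\beta-1}$ and $\|W_{M,2}\|_{L^2L^\infty}\lesssim M^{-1}$. For $j=0,1$, the function $b=1_{t\ge1}(P_Ma_1^*)\nabla^jP_Na$ therefore satisfies
\[
\|\jb x^{2\beta}b\|_{L^\infty L^\infty}\lesssim M^{\beta-1-\sigma_0}N^{\beta-\sigma_0},\qquad
\|b\|_{L^1L^\infty}+\|\jb x^\beta b\|_{L^2L^\infty}\lesssim M^{\beta-1-\sigma_0}N^{-\sigma_0}.
\]
By \eqref{b2}, with $\max(M,N)$ in place of $M$, we get $\|b\nabla y\|_{X'}\lesssim(MN)^{-3\kappa}\|y\|_X$. Sum in $M$ and $N$, and use \eqref{Zmult} for $a_2,\dots,a_k$.
\end{proof}

\begin{lem}\label{driftS}
Under the assumptions of Lemma \ref{drift},
\begin{equation}\label{Sv}
\|y\|_S\le C_A(\|y(0)\|_2+\|L_vy\|_{S'}).
\end{equation}
\end{lem}

\begin{proof}
Write $L_v=L+(b_0+b_1)\cdot\nabla$ with $b_1=2z\Gamma(v)\nabla P_{>J}v$. By \eqref{back} and Proposition \ref{multi}, we can fix $J=J(A)$ so that $\mathcal B=-\Du\, b_1\cdot\nabla$ has norm at most $1/2$ on $S$. By \eqref{b1} and \eqref{Zmult}, the operators $b_0\cdot\nabla$ and $b_1\cdot\nabla$ map $X$ to $X'$, with norms at most $C_A$ and $C_{A,K}$ respectively.

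Let $y_*=G(t)y(0)+\Du L_vy$ and $y_k=\sum_{j=0}^k\mathcal B^jy_*$. Then $\|y_k\|_S\le2\|y_*\|_S$, $y_k(0)=y(0)$, and
\[
L_v(y_k-y)=b_0\cdot\nabla y_k+b_1\cdot\nabla\mathcal B^ky_* .
\]
Apply Lemma \ref{drift} to $y_k-y$ and let $k\to\infty$. This gives $\|y\|_X\le C_A\|y_*\|_S$. Now \eqref{Sv} follows from $y=y_*+\mathcal By-\Du(b_0\cdot\nabla y)$.
\end{proof}

For $|\eta|\le1$ let $\nabla_\eta=\nabla-i\eta$ and $Q_\eta(a,y)=\nabla_\eta a\cdot\nabla_\eta y$. If $u$ solves \eqref{GL}, then its Galilean transform $e^{i\eta\cdot x-i|\eta|^2t}u(t,x-2t\eta)$ solves
\begin{equation}\label{GLeta}
Lu=-z\Gamma(u)Q_\eta(u,u)-\nu(2i\eta\cdot\nabla+|\eta|^2)u .
\end{equation}
The next proposition is our main deterministic result.

\begin{prop}\label{par}
For each $A>0$ there is $T_A\in(0,\infty]$, with $T_A=\infty$ for small $A$, such that the following holds. Let $0<T\le T_A$, $\nu T\le1$, $|\eta_0|\le1$ and $M\ge1$. Let $(u_\theta)_{|\theta|\le1}$ be a continuous family in $C([0,T];\Sch)$, where $u_\theta$ solves \eqref{GLeta} with $\eta=\theta\eta_0$. Assume that $\theta\mapsto u_\theta(0)\in L^2$ is smooth, and that
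\[
\|u_\theta\|_Y\le A,\qquad \|\partial_\theta^ju_\theta(0)\|_2\le AM^j\quad(0\le j\le\ell+1).
\]
Then $\theta\mapsto u_\theta\in L^\infty L^2$ is of class $C^\ell$ near $\theta=0$. There it satisfies $\|\partial_\theta^ju_\theta\|_{L^\infty L^2}\le C_AM^j$ for $0\le j\le\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: expansion around a background.} Let either $v=0$ and $A\le1$, or $v$ be a $(CA,K)$-background and $T\le T(CA,K)$. In both cases \eqref{back} and \eqref{Sv} hold, with absolute constants in the first case. For small $w$,
\[
\Gamma(v+w)=\sum_{m\ge0}\Gamma_m(w),\qquad \Gamma_m(w)=2\rho(\bar v+\bar w)\big(-\rho(\bar vw+v\bar w+|w|^2)\big)^m .
\]
For $u=v+w$, Eq. \eqref{GLeta} reads $L_vw=\sum_m\mathcal R_m(\eta,w)$. Here $\mathcal R_m=-z\Gamma_m(w)Q_\eta(u,u)$ for $m\ge1$, and
\[
\mathcal R_0=-z\Gamma_0(w)Q_\eta(u,u)+2z\Gamma(v)\nabla v\cdot\nabla w-\nu(2i\eta\cdot\nabla+|\eta|^2)u-Lv .
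\]
The map $\mathcal R_m$ is a polynomial of degree at most $2m+3$ in $(w,\bar w)$, and of degree at most $2$ in $\eta$.

Suppose that $|\eta|$, $\|w\|_Z$, $\|w'\|_Z$ and $\|v\|_{L^2W^{1,\infty}}$ are at most $r$, where $r$ is small in terms of $A$. We claim that
\begin{equation}\label{Lip}
\|\mathcal R_m(\eta,w)-\mathcal R_m(\eta,w')\|_{S'}\le C_Ar2^{-m}\|w-w'\|_S,
\end{equation}
with $C_A$ independent of $r$ and $K$. Put $y=w-w'$, $u'=v+w'$ and $a=u+u'$. Then
\begin{align*}
\Gamma_m(w)Q_\eta(u,u)-\Gamma_m(w')Q_\eta(u',u')={}&(\Gamma_m(w)-\Gamma_m(w'))Q_\eta(u,u)-i\Gamma_m(w')\,y\,\eta\cdot\nabla_\eta a\\
&+\Gamma_m(w')(\nabla a\cdot\nabla y-ia\,\eta\cdot\nabla y).
\end{align*}
We have $|\Gamma_m(w)-\Gamma_m(w')|\le C_A2^{-m}|y|$ and $|\Gamma_m(w')|\le2^{1-m}|u'|$. By \eqref{grad}, the first line on the right has $L^1L^2$ norm at most $C_Ar^22^{-m}\|y\|_S$.

In the second line, write $\rho=1+(\rho-1)$, expand, and apply Proposition \ref{multi}. For $m\ge1$ this gives the bound $C_A^{m+1}r^m\|y\|_S$. For $m=0$, the term $2\Gamma(v)\nabla v\cdot\nabla y$ cancels in $\mathcal R_0$, and every other term contains a factor $w^*$, $w'^*$ or $\eta$. Finally, by \eqref{S} and $\nu T\le1$,
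\[
\nu\|(2i\eta\cdot\nabla+|\eta|^2)y\|_{L^1L^2}\lesssim r\|y\|_S .
\]
This proves \eqref{Lip}.

\emph{Step 2: choice of the background.} Given $r'>0$, we arrange that
\begin{equation}\label{close}
|\theta|+\|u_\theta-v\|_Z+\|v\|_{L^2W^{1,\infty}}\le r'\qquad\text{for }|\theta|\le r_1/M,
\end{equation}
with $r_1=r_1(A,r')>0$. By \eqref{grad} and \eqref{GLeta},
\[
\|Lu_\theta\|_{L^1(0,t;L^\infty)}\lesssim(A+A^2)t^{2\sigma-1},\qquad t\le\min(T,1).
\]
If $A$ is small in terms of $r'$, we can therefore take $v=0$, with no restriction on $T$.

Otherwise take $v=P_{\le K}u_0(0)$ and $T\le1/K$. The frequencies $N\ge K$ contribute at most $CAK^{-\kappa}$ to the supremum in $\|u_\theta-v\|_Z$. Fix $K$ so that this is less than $r'/2$. For $N<K$, the last display and Bernstein's inequality give
\[
|P_N(u_\theta(t)-v)|\le C_{A,K}\min\big(\jb x^{-3},T^{2\sigma-1}+r_1\big)\le C_{A,K}\jb x^{-2}(T^{2\sigma-1}+r_1)^{1/3}.
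\]
Also $\|L(u_\theta-v)\|_{L^1L^\infty}+\|v\|_{L^2W^{1,\infty}}\le C_{A,K}(T^{2\sigma-1}+T^{1/2})$. So \eqref{close} holds when $r_1$ and $T$ are small in terms of $A$ and $r'$.

\emph{Step 3: approximation by trigonometric polynomials.} Substitute $\theta=r_1M^{-1}\sin\vartheta$, and regard $w=u_\theta-v$ as a periodic function of $\vartheta$. Let $V_\lambda$, $\lambda>0$, be the Fourier multiplier in $\vartheta$ with symbol $\chi_0(\cdot/\lambda)$. Here $\chi_0$ is smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The kernels of $V_\lambda$ are bounded in $L^1$. Hence \eqref{close} with $r'=r/C$ allows us to use \eqref{Lip} with $w'=V_\lambda w$. Put
\[
E(\lambda)=\sup_\vartheta\|(1-V_\lambda)w\|_S .
\]
Let $\lambda\ge4$ and $\lambda_m=\lambda/(8m+12)$. Then $\mathcal R_m(\eta,V_{\lambda_m}w)$ is a trigonometric polynomial of degree at most $2\lambda_m(2m+3)+2\le\lambda$. So it is annihilated by $1-V_\lambda$. Apply $1-V_\lambda$ to the equation for $w$. By \eqref{Sv}, \eqref{Lip} and the smoothness of the data,
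\[
E(\lambda)\le C_A\lambda^{-\ell-1}+C_Ar\sum_m2^{-m}E(\lambda_m).
\]
Now fix $r$ so that $C_Ar\sum_m2^{-m}(8m+12)^{\ell+1}\le1/2$. This determines $K$, $r_1$ and $T_A$ in terms of $A$.

We have $\mathcal R_m(\eta,0)=0$ for $m\ge1$, and $\|\mathcal R_0(\eta,0)\|_{L^1L^2}\le C_A$. Thus \eqref{Sv} and \eqref{Lip} with $w'=0$ give $\|w\|_S\le C_A$. In particular $E(\lambda)\le C_A$ for $\lambda<4$. Multiply the inequality for $E$ by $\lambda^{\ell+1}$, take the supremum over a bounded range of $\lambda$, and absorb the sum. We get $E(\lambda)\le C_A\lambda^{-\ell-1}$ for all $\lambda$.

Bernstein's inequality for the polynomials $(V_{2\lambda}-V_\lambda)w$ now shows that $w$ is bounded by $C_A$ in $C^\ell_\vartheta(L^\infty L^2)$. It remains to substitute $\vartheta=\arcsin(M\theta/r_1)$ for $|\theta|\le r_1/(2M)$.
\end{proof}

\section{Pointwise estimates for random data}

For $c\in\ell^2(\mathbb Z^n)$, with norm $\|c\|$, put
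\[
f[c]=\sum_kc_ke^{ik\cdot x}\varphi_k(x),\qquad c^K=(c_k1_{|k|\le K})_k .
\]
By almost orthogonality, $\|f[c]\|_2\lesssim\|c\|$. The same holds with any other bounded family in $\Sch$ in place of $(\varphi_k)$. For finitely supported $c$, let $u[c]$ be the Schwartz solution of \eqref{GL} with data $f[c]$, given by Lemma \ref{smooth}.

Fix $A>0$ and put $T_A^*=T_{C_0A}$, where $C_0$ is a large constant. Let $T\le T_A^*$ and $\nu T\le1$. We say that a finitely supported $c$ is \emph{$(\nu,T)$-admissible} if $\|\jb k^{s_0}c\|\le A$ and if, for every $K$, the solution $u[c^K]$ exists on $[0,T]$ with $\|u[c^K]\|_{Y_T}\le A$. When $T=0$ we omit the condition on the $Y$ norm.

For $h\in\R^n$, let $\tau_h^M$ multiply $c_k$ by $e^{ik\cdot h}$ when $|k|>M$, and leave the other coefficients unchanged.

\begin{lem}\label{adm}
Let $c$ be $(\nu,T)$-admissible. Then
\begin{gather}
\|\jb x^\ell e^{-it\Delta}u[c]\|_{L^\infty L^2}\le C_A,\qquad \|u[c^K]\|_{L^\infty H^\ell}\le C_AK^\ell,\label{a1}\\
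\|u[c^{2K}]-u[c^K]\|_{L^\infty H^q}\le C_AK^{q-s_0(1-\delta)},\qquad 0\le q\le2.\label{a2}
\end{gather}
If $c'$ is $(\nu',T)$-admissible and $u'$ denotes solutions with damping $\nu'$, then
\begin{equation}\label{a3}
\|u[c]-u'[c']\|_{L^\infty L^2}\le C_A\big(\|c-c'\|+(|\nu-\nu'|T)^{\sigma/2}\big).
\end{equation}
If $\tau_h^Mc$ is $(\nu,T)$-admissible for all $h$, then the mean $U$ of $u[\tau^M_hc]$ over $h\in[0,2\pi]^n$ satisfies
\begin{equation}\label{a4}
\|U\|_{L^\infty H^\ell}\le C_AM^\ell .
\end{equation}
\end{lem}

\begin{proof}
We use Proposition \ref{par} and Lemma \ref{stab}. For $T=0$ their conclusions are immediate bounds on the data, so no $Y$ norm is needed.

Let $u_\theta$ be the Galilean transform of $u[c]$ with $\eta=\theta e_j$. This transform shifts frequencies by at most $1$ and positions by at most $2t$. So $\|u_\theta\|_Y\lesssim A$ by \eqref{W}. Since $e^{-it\Delta}u_\theta=e^{i\theta x_j}e^{-it\Delta}u[c]$, Proposition \ref{par} with $M=1$ gives the first bound in \eqref{a1}. The second comes from the family $u[c^K](t,x+\theta e_j)$, with $\eta_0=0$ and $M=K$.

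The map $\Pi$ is bi-Lipschitz on bounded sets. So Lemma \ref{stab} and \eqref{grad} give \eqref{a3} when $\nu=\nu'$. In particular, the difference in \eqref{a2} is at most $C_AK^{-s_0}$ in $L^\infty L^2$. Interpolation with \eqref{a1} proves \eqref{a2}. Summing \eqref{a2} with $q=2$ gives $\|u'[c'^K]\|_{L^\infty H^2}\le C_AK^{2-\sigma}$. Comparing both solutions with $u'[c'^K]$ by Lemma \ref{stab}, we find
\[
\|u[c]-u'[c']\|_{L^\infty L^2}\le C_A\big(\|c-c'\|+K^{-\sigma}+|\nu-\nu'|TK^{2-\sigma}\big).
\]
The choice $K\sim(|\nu-\nu'|T)^{-1/2}$ proves \eqref{a3}.

For \eqref{a4}, set $v_h(t,x)=u[\tau_h^Mc](t,x-h)$. This is a solution of \eqref{GL}, and $\|v_h\|_Y\lesssim A$ for bounded $h$. By \eqref{a1} and Lemma \ref{smooth}, the family is locally bounded in $C([0,T];\Sch)$. By \eqref{a3} and interpolation, it is continuous in that space. Its data are
\[
v_h(0,x)=\sum_{|k|\le M}c_ke^{ik\cdot(x-h)}\varphi_k(x-h)+\sum_{|k|>M}c_ke^{ik\cdot x}\varphi_k(x-h).
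\]
Each derivative in $h$ therefore costs at most $CM$ in $L^2$. Proposition \ref{par} shows that $v_h$ is $C^\ell$ in each variable $h_j$, with $\|\partial_{h_j}^\ell v_h\|_{L^\infty L^2}\le C_AM^\ell$ for $h\in[0,2\pi]^n$. The function $e^{ih\cdot\xi}\hat v_h(t,\xi)$ is periodic in $h$, and its mean is $\hat U$. Integration by parts gives
\[
(-i\xi_j)^\ell\hat U=(2\pi)^{-n}\int_{[0,2\pi]^n}e^{ih\cdot\xi}\,\partial_{h_j}^\ell\hat v_h\,dh,
\]
and \eqref{a4} follows.
\end{proof}

Define
\[
\Theta_N(t,x)=N^{n/2}\jb t^{-1/4}W_{N,4}(t,x),\qquad \Lambda_N(t,x)=N\jb t\jb{x/\jb{Nt}} .
\]

\begin{lem}\label{disp}
If $\|\jb x^\ell f\|_2\le B$, then $|P_Ne^{it\Delta}f(x)|\le C_B\Theta_N(t,x)\|\tilde P_Nf\|_2^{1-\delta}$.
\end{lem}

\begin{proof}
Let $\Psi_N(t)$ be the kernel of $P_Ne^{it\Delta}$. If $Nt\le1$, then Plancherel's theorem gives $\|\jb x^4\Psi_N(t)\|_2\lesssim N^{n/2}$. If $Nt\ge1$, we use $x^\alpha\Psi_N(t)=e^{it\Delta}(x-2it\nabla)^\alpha\Psi_N(0)$ and the $L^1$--$L^\infty$ estimate. They give
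\[
|\Psi_N(t,x)|\lesssim t^{-n/2}\jb{x/(Nt)}^{-4}\lesssim\Theta_N(t,x),
\]
since $n\ge2$. In both cases $|P_Ne^{it\Delta}f|\lesssim\Theta_N\|\jb x^{n+4}\tilde P_Nf\|_2$. Conclude by H\"older's inequality, using $(n+4)/\ell\le\delta$.
\end{proof}

Let $\bc=(\eps g_k\jb k^{-s-n/2})_k$, so that \eqref{data} is $f[\bc]$. Let $J(k)$ be the least dyadic number with $|k|\le J(k)$. For $\gamma=(K,(h_J)_{J\le K})$ with $h_J\in(\R/2\pi\mathbb Z)^n$, define
\[
(\gamma\bc)_k=1_{|k|\le K}\,e^{ik\cdot h_{J(k)}}\bc_k .
\]
Let $\mathcal K_K$ be the set of all $\gamma\bc$ with truncation level at most $K$. It is a compact subset of a finite dimensional space. It is invariant under the truncations and under all the maps $\tau_h^M$.

\begin{prop}\label{main}
For every $A,\eps>0$ there is a random variable $\Xi_A$ with
\[
\mathbb P(\Xi_A>\lambda)\le C_Ae^{-\lambda^2/C_A},\qquad \|\jb k^{s_0}\bc\|\le\eps\Xi_A,
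\]
such that the following holds for all $K$, $\nu$ and $T$. If every element of $\mathcal K_K$ is $(\nu,T)$-admissible, then for $c\in\mathcal K_K$, $t\le T$ and all $N$ and $x$,
\begin{equation}\label{improve}
\frac{N^\sigma|P_Nu[c](t,x)|}{W_{N,3}(t,x)}\le\frac A4+C_A\big((\eps\Xi_A)^{1/4}+\eps\Xi_A\big)\Lambda_N(t,x)^{-\delta}.
\end{equation}
\end{prop}

\begin{proof}
For $N\le R$, consider the deterministic set of pairs $(c,p)$, $p=(\nu,t,x)$, such that $c$ is $(\nu,t)$-admissible and $R\le\Lambda_N(t,x)<2R$. On this set $p\in[-2R,2R]^{n+2}$, and we define
\[
F_{N,R}(c,p)=\Theta_N(t,x)^{-1}P_Nu[c](t,x).
\]
We claim that, for some $C_1=C_1(n)$,
\begin{equation}\label{Hol}
|F_{N,R}(c,p)-F_{N,R}(c',p')|\le C_A\big(\|c-c'\|^{1-\delta}+R^{C_1}|p-p'|^\kappa\big).
\end{equation}
Suppose that $t\le t'$, and let $u'$ be the solution associated with $(c',\nu')$. By Bernstein's inequality, \eqref{GL} and \eqref{grad},
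\[
\|P_Nu'\|_{L^\infty W^{1,\infty}}\le C_AN^{1+n/2},\qquad
\|P_Nu'(t')-P_Nu'(t)\|_\infty\le C_A\big(N^2|t-t'|+|t-t'|^{2\sigma-1}\big).
\]
The function $\Theta_N^{-1}$ and its gradient are bounded by a power of $R$. So we may replace $(t',x')$ by $(t,x)$, with an error allowed by \eqref{Hol}. At $(t,x)$, apply Lemma \ref{disp} to $e^{-it\Delta}(u[c]-u')(t)$, using \eqref{a1} and \eqref{a3}. This proves \eqref{Hol}.

The right side of \eqref{Hol} is a metric. By McShane's extension theorem, $F_{N,R}$ extends to $\ell^2\times[-2R,2R]^{n+2}$ and still satisfies \eqref{Hol}, with $2C_A$ in place of $C_A$. Let $\Xi=\Xi_A$ be given by Lemma \ref{gauss} for these extensions, divided by $2C_A$. The number $\zeta=\zeta(A)$ in that lemma is chosen below.

Now let $c\in\mathcal K_K$ be as in the statement. Choose $R$ and $M$ with $R\le\Lambda_N(t,x)<2R$ and $M\le N^{1-\delta}<2M$. Put $\mu=M^{-(s+n/2)(1-\delta)}$. All the sequences $\tau_h^Mc$ are admissible, so the extension agrees with the original function at these points. Averaging \eqref{G} in $h$, we obtain
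\[
|P_Nu[c]-P_NU|(t,x)\le C_A\big((\eps\Xi)^{1-\delta}+\zeta\big)R^\delta\mu\,\Theta_N .
\]
By \eqref{a3} with $c'=0$ and $\nu'=\nu$, and by \eqref{a4},
\[
\|\tilde P_NU(t)\|_2\le C_A\min(\eps\Xi,N^{-\delta\ell})\le C_A(\eps\Xi)^{1/2}N^{-n-4}.
\]
Hence Lemma \ref{disp} and \eqref{a1} give $|P_NU(t,x)|\le C_A(\eps\Xi)^{(1-\delta)/2}\mu\,\Theta_N$.

Finally, $\Theta_N\le N^{n/2}(N/R)^{2\delta}W_{N,3}$, because $2\delta\le1/4$. By \eqref{delta},
\[
N^\sigma R^\delta\mu\,\Theta_N\lesssim R^{-\delta}W_{N,3}.
\]
Adding the two bounds and taking $\zeta$ small in terms of $A$, we get \eqref{improve}.
\end{proof}

\section{Global well-posedness for small data}

The following lemma is used for both small and large data.

\begin{lem}\label{boot}
Let $\|\jb k^{s_0}\bc\|\le A$. Let $T_*>0$ be finite, with $T_*\le T_A^*$ and $\nu T_*\le1$. Assume that, for all $K$ and all $T\in[0,T_*]$,
\begin{equation}\label{H}
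\text{every $c\in\mathcal K_K$ is $(\nu,T)$-admissible}\ \Longrightarrow\ \sup_{c\in\mathcal K_K}\|u[c]\|_{Y_T}\le A/2 .
\end{equation}
Then every $\bc^K$ is $(\nu,T_*)$-admissible. On $[0,T_*]$ there is a solution $u\in C([0,T_*];H^\sigma)$ of \eqref{GL} with data $f[\bc]$, and
\begin{equation}\label{conv}
\|u\|_Y\le A,\qquad \|u\|_{L^\infty H^\sigma}\le C_A,\qquad \|u-u[\bc^K]\|_{L^\infty H^\sigma}\le C_AK^{\sigma-s_0(1-\delta)} .
\end{equation}
Moreover, $\Pi(u)$ is the only weak solution of \eqref{LL} with its data in the class \eqref{class}.
\end{lem}

\begin{proof}
Fix $K$. The set of $T\in[0,T_*]$ for which all elements of $\mathcal K_K$ are admissible is an interval containing $0$. On this interval the solutions are bounded in $H^\ell$, by \eqref{a1}. By Lemma \ref{smooth}, they extend a fixed time beyond it and form a bounded set in $C^1_t\Sch$. So the functions $T\mapsto\|u[c]\|_{Y_T}$, $c\in\mathcal K_K$, are equicontinuous. The interval is therefore closed, and by \eqref{H} it is open in $[0,T_*]$. Hence it is all of $[0,T_*]$.

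Now \eqref{a2} with $q=\sigma$ gives a limit $u$ satisfying \eqref{conv}. Each dyadic piece converges uniformly, and the $Y$ bound controls the tails. So $u[\bc^K]\to u$ in $L^\infty L^\infty\cap L^2W^{1,\infty}$. We can then pass to the limit in \eqref{GL} and \eqref{LL}.

The first two conditions in \eqref{class} are clear. For the third, put $f_N=e^{-it\Delta}P_Nu$. Interpolation between \eqref{a1} and \eqref{conv} gives $\|\jb xf_N\|_2\le C_AN^{-\sigma(1-\delta)}$. Since $2it\nabla P_Nu=e^{it\Delta}(xf_N)-xP_Nu$, we have
\[
\|\jb x^{-1}\nabla P_Nu(t)\|_2\le C_A\min(N,t^{-1})N^{-\sigma(1-\delta)} .
\]
The $L^2_t$ norm of the right side is at most $C_AN^{1/2-\sigma(1-\delta)}$, which is summable by \eqref{delta}. Uniqueness follows from Lemma \ref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $A$ so small that $T_A^*=\infty$. By \eqref{improve}, there is $r>0$ such that, on the event $\{\eps\Xi_A\le r\}$, the assumptions of Lemma \ref{boot} hold for all $\nu$ and all positive $T_*\in I_\nu$. This event has probability at least $1-Ce^{-1/(C\eps^2)}$. Lemma \ref{boot} and \eqref{grad} give every claim except scattering.

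Let $\nu=0$. Since $|\Gamma(u)|\le2|u|$, the nonlinearity of $u[\bc^K]$ belongs to $L^1(0,\infty;L^2)$, by \eqref{grad} and \eqref{a1}. So $e^{-it\Delta}u[\bc^K](t)$ converges in $L^2$ as $t\to\infty$. It is bounded in $H^\ell$, so it converges in $H^\sigma$. The convergence in \eqref{conv} is uniform in $t\ge0$, and hence $e^{-it\Delta}u^0(t)$ also converges in $H^\sigma$.
\end{proof}

\section{The limit $\nu\to0$}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $u^\nu[\bc^K]$ for the smooth solution with damping $\nu$. If $\nu T\le1$, then $\bc^K$ is both $(\nu,T)$-admissible and $(0,T)$-admissible. By \eqref{a3},
\[
\|u^\nu[\bc^K]-u^0[\bc^K]\|_{L^\infty L^2}\le C_A(\nu T)^{\sigma/2},
\]
uniformly in $K$. Letting $K\to\infty$ gives the stated rate. Interpolating with \eqref{a1} and using \eqref{conv}, we also get
\[
\|u^\nu-u^0\|_{L^\infty H^\sigma}\le C_AK^{\sigma}(\nu T)^{\frac\sigma2(1-\sigma/\ell)}+C_AK^{\sigma-s_0(1-\delta)} .
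\]
Let first $\nu\to0$ and then $K\to\infty$.
\end{proof}

\section{Local well-posedness for large data}

\begin{proof}[Proof of Theorem \ref{T3}]
Almost surely, $\Xi_A<\infty$ for every integer $A\ge1$. Fix such a realization. For any integer $A\ge\|\jb k^{s_0}\bc\|$, all elements of all the sets $\mathcal K_K$ are $(\nu,0)$-admissible. So \eqref{improve} with $T=0$ shows that
\[
A_0=\sup_K\sup_{c\in\mathcal K_K}\sup_NN^\sigma\|\jb x^3P_Nf[c]\|_\infty<\infty .
\]
Now fix an integer $A\ge4A_0+\|\jb k^{s_0}\bc\|$. We check \eqref{H}.

By \eqref{improve}, there is $\Lambda_*<\infty$, independent of $K$ and $\nu$, such that the left side of \eqref{improve} is at most $A/2$ wherever $\Lambda_N\ge\Lambda_*$. At the remaining points, $N$ and $|x|$ are at most $\Lambda_*$. There we use
\[
\|P_Nu[c](t)-P_Nf[c]\|_\infty\le C_AN^2t^{2\sigma-1},\qquad t\le1,
\]
which follows from \eqref{GL} and \eqref{grad}. It shows that the left side of \eqref{improve} is at most $A/4+C_{A,\Lambda_*}t^{2\sigma-1}$ at these points.

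Thus \eqref{H} holds for some $T_*\in(0,\min(1,T_A^*)]$ which does not depend on $\nu$. Lemma \ref{boot} and the argument of Section 6 complete the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Smooth solutions and uniqueness}

We use the following known result for $\nu=0$; see \cite{SSB,DW,McG}. There is an integer $\ell_0=\ell_0(n)>n/2+2$ such that, for $\phi_0\in\phi_\infty+H^\infty$, Eq. \eqref{LL} has a solution in $C([0,t_0];\phi_\infty+H^\infty)$. The time $t_0>0$ depends only on a bound for $\|\phi_0-\phi_\infty\|_{H^{\ell_0}}$. For $m\ge\ell_0$, the $H^m$ norm of $\phi-\phi_\infty$ on $[0,t_0]$ is bounded in terms of its initial value. For fixed $\nu>0$, the same statement for \eqref{GL} is standard semilinear parabolic theory.

\begin{lem}\label{smooth}
Fix $\nu\in[0,1]$. For $f\in\Sch$, Eq. \eqref{GL} has a unique solution in $C([0,t_0];\Sch)$, where $t_0$ depends only on $\nu$ and on a bound for $\|f\|_{H^{\ell_0}}$. Bounded sets of data in $\Sch$ give bounded sets in $C^1([0,t_0];\Sch)$.
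\end{lem}

\begin{proof}
After shortening $t_0$, the map $\phi$ stays away from $-\phi_\infty$. So we have a solution $u\in C([0,t_0];H^\infty)$, with bounds, and it is unique by Lemma \ref{stab}. It satisfies $|Lu|\le C|u|$, where $C$ depends on the $H^{\ell_0}$ bound. For $0<\lambda\le1$ let $\varrho=\jb x/\jb{\lambda x}$, so that $\varrho\ge1$ and $|\nabla\varrho|\lesssim1$. Put $d_j=\|\varrho^{m-j}\nabla^ju\|_2$. Integration by parts gives $d_j^2\lesssim d_{j-1}(d_j+d_{j+1})$ for $0<j<m$, and hence $d_j\lesssim d_0+d_m$. The equation gives $\frac d{dt}d_0^2\le Cd_0(d_0+d_1)$. Apply Gronwall's lemma and let $\lambda\to0$. This bounds all Schwartz seminorms of $u$. Continuity in $t$ follows by interpolation, and the equation bounds $u_t$.
\end{proof}

The next lemma is a version, for the sphere, of the geometric difference estimates in \cite{McG,SW}.

\begin{lem}\label{stab}
Let $\phi$ and $\psi$ be weak solutions of \eqref{LL} in the class \eqref{class}, with dampings $\nu$ and $\nu'$. If $\nu\ne\nu'$, assume that $\psi$ is smooth. Then
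\[
\|\phi-\psi\|_{L^\infty L^2}\le\big(\|\phi(0)-\psi(0)\|_2+|\nu-\nu'|\|\Delta\psi\|_{L^1L^2}\big)\exp\big(C\|(\nabla\phi,\nabla\psi)\|^2_{L^2L^\infty}\big).
\]
The term with $\Delta\psi$ is absent if $\nu=\nu'$.
\end{lem}

\begin{proof}
Put $q=\phi-\psi$. Then $q\in L^2H^1_{\rm loc}$ and $q_t\in L^2H^{-1}_{\rm loc}+L^1L^\infty$, so we may multiply the equation for $q$ by $q$ times a cutoff. Since $q\cdot\phi=-q\cdot\psi=|q|^2/2$, we obtain in the sense of distributions
\begin{align*}
\tfrac12\partial_t|q|^2={}&\sum_j\partial_j\big[q\cdot(\phi\times\partial_j\phi-\psi\times\partial_j\psi+\nu\partial_jq)\big]+\sum_j\det(q,\partial_j\phi,\partial_j\psi)\\
&-\nu|\nabla q|^2+\tfrac\nu2|q|^2(|\nabla\phi|^2+|\nabla\psi|^2)+(\nu-\nu')\,q\cdot(\Delta\psi+|\nabla\psi|^2\psi).
\end{align*}
The components of $q$, $\partial_j\phi$ and $\partial_j\psi$ along $\phi$ are $|q|^2/2$, $0$ and $q\cdot\partial_j\psi$. Expanding the determinant in these components gives
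\[
|\det(q,\partial_j\phi,\partial_j\psi)|\le\tfrac32|q|^2|\partial_j\phi||\partial_j\psi|.
\]
Also $\Delta\psi+|\nabla\psi|^2\psi$ is the tangential part of $\Delta\psi$, so its length is at most $|\Delta\psi|$. Integrate against a cutoff at scale $R$. The divergence term contributes at most
$C\|q\|_{L^2L^2(|x|\ge R)}\|\jb x^{-1}(\nabla\phi,\nabla\psi)\|_{L^2L^2}$,
which tends to $0$ as $R\to\infty$. Gronwall's lemma completes the proof.
\end{proof}

\subsection{A Gaussian lemma}

We use the Gaussian isoperimetric inequality in the following form \cite{Le}. If a Borel subset of $\mathbb C^d$ has standard Gaussian measure at least $1/2$, then its closed $\lambda$-neighborhood has measure at least $1-e^{-\lambda^2/2}$. Consequently, if a real function satisfies $|H(g)-H(g')|\le(B|g-g'|)^{1-\delta}$, then it differs from its median by more than $(B\lambda)^{1-\delta}$ with probability at most $2e^{-\lambda^2/2}$.

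\begin{lem}\label{gauss}
For $N\le R$, let $F_{N,R}:\ell^2\times[-2R,2R]^{n+2}\to\mathbb C$ be deterministic functions satisfying \eqref{Hol} with $C_A=1$. Let $0<\zeta<1$. There is a random variable $\Xi$ such that $\mathbb P(\Xi>\lambda)\le C_\zeta e^{-\lambda^2/C_\zeta}$, $\|\jb k^{s_0}\bc\|\le\eps\Xi$, and
\begin{equation}\label{G}
|F_{N,R}(\gamma\bc,p)-F_{N,R}(\tau_h^M\gamma\bc,p)|\lesssim\big((\eps\Xi)^{1-\delta}+\zeta\big)R^\delta M^{-(s+n/2)(1-\delta)}
\end{equation}
for all $N\le R$, $\gamma$, $h$ and $p$. Here $M$ is determined by $M\le N^{1-\delta}<2M$.
\end{lem}

\begin{proof}
Fix $N,R,\gamma,h,p$, and condition on $(g_k)_{|k|\le M}$. By the rotation invariance of each $g_k$, the two terms in \eqref{G} have the same conditional law. So their real and imaginary parts have the same medians. Each term depends on finitely many of the remaining Gaussian variables, and satisfies the H\"older condition above with $B=\eps M^{-s-n/2}$. Hence the left side of \eqref{G} is at most
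\begin{equation}\label{G1}
4\big(\eps M^{-s-n/2}\lambda R^\delta\big)^{1-\delta}
\end{equation}
outside an event of probability $8\exp(-\lambda^2R^{2\delta}/2)$.

For each pair $(N,R)$ we now choose a finite net of parameters. Replace the truncation level $K$ of $\gamma$ by $\min(K,N^{2n})$. Round $h$ and the remaining $h_J$ to a grid of mesh $N^{-3n}$. Since $s_0>1/2$, this changes $\gamma\bc$ and $\tau_h^M\gamma\bc$ by at most $CN^{-n}\|\jb k^{s_0}\bc\|$ in $\ell^2$. Round $p$ to a grid of mesh $(\zeta R^{-C_1-n})^{1/\kappa}$. Since $N^{-n}\le M^{-s-n/2}$, the left side of \eqref{G} changes in total by at most
\[
C\big(\|\jb k^{s_0}\bc\|^{1-\delta}+\zeta\big)M^{-(s+n/2)(1-\delta)} .
\]
The net has at most $C_\zeta\exp(C\log^22R)$ points.

Let $\Xi'$ be the least $\lambda\ge1$ for which the bound \eqref{G1} holds at all points of all the nets. For $\lambda\ge1$,
\[
\mathbb P(\Xi'>\lambda)\le C_\zeta\sum_{N\le R}\exp\big(C\log^22R-\lambda^2R^{2\delta}/2\big)\le C_\zeta e^{-\lambda^2/4}.
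\]
Finally, $\sum_k\jb k^{2s_0-2s-n}<\infty$, so Jensen's inequality shows that $\eps^{-1}\|\jb k^{s_0}\bc\|$ has a Gaussian tail. Take $\Xi=\max(\Xi',\eps^{-1}\|\jb k^{s_0}\bc\|)$.
\end{proof}

\end{document}
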